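\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[all]{xy}

\newtheorem{theorem}{Theorem}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{remark}{Remark}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb Z}
\newcommand{\F}{\mathbb F}
\newcommand{\CP}{\mathbb CP}
\newcommand{\Sph}{\mathbb S}
\newcommand{\ud}{\underline d}
\newcommand{\fg}{\mathfrak g}
\newcommand{\ft}{\mathfrak t}
\newcommand{\KO}{\mathrm{KO}}
\newcommand{\Ph}{\mathrm{Ph}}
\newcommand{\Ext}{\mathrm{Ext}}

\begin{document}

\title{Twisted cobordism and the Sullivan conjecture for complete intersections}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The Sullivan conjecture predicts that a complex projective complete intersection of dimension $n\geq 3$ is determined up to diffeomorphism by its total degree, Pontrjagin classes and Euler characteristic. We prove it for all $n\leq 11$, extending the known cases $n=3,4$. In every dimension we prove it unless the total degree is divisible by $2^{10}$ or by the sixth power of an odd prime. The method is to view the cobordism class of a complete intersection as a section of a bundle of spectra over projective space. Integrality of the Pontrjagin character controls the twist, and the Atiyah-Hirzebruch and Adams spectral sequences control the section. We do not prove the conjecture in full.
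\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Grady and Sati \cite{GS} treat twisted KO-theory as a bundle of spectra over its space of twists, a Postnikov section of $BO$. They compute with the Atiyah-Hirzebruch spectral sequence (AHSS), and they obtain divisibility theorems, Rokhlin's among them, by asking which rational classes lift through the Pontrjagin character. Here we work in a similar setting, a cobordism theory twisted by a higher Postnikov section, with the aim of classifying complete intersections.

\medskip
A complete intersection $X_n(\ud)\subset\CP^{n+k}$ of multidegree $\ud=(d_1,\dots,d_k)$ is a transverse intersection of hypersurfaces of degrees $d_i$. As observed by Thom, its diffeomorphism type depends only on $n$ and $\ud$. Its Pontrjagin classes are integer multiples of powers of the hyperplane class. These integers, the total degree $d=d_1\cdots d_k$, and the Euler characteristic form the \emph{Sullivan data}. The \emph{Sullivan conjecture} asserts that complete intersections of the same dimension $n\geq3$ with equal Sullivan data are diffeomorphic (see \cite{CN}).

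\medskip
The case $n=3$ follows from the classification of 6-manifolds by Wall \cite{Wa} and Jupp \cite{Ju}. Libgober and Wood \cite{LW} showed that distinct multidegrees can give diffeomorphic manifolds. Kreck and Traving \cite{Kr}\cite{Tr} reduced the conjecture to a question in twisted cobordism. Using the Adams filtration, they proved it when
\[
\nu_p(d)\geq \tfrac{2n+1}{2(p-1)}+1\qquad\text{for all primes $p$ with } p(p-1)\leq n+1,
\]
where $\nu_p$ is the $p$-adic valuation. Classification up to homeomorphism is due to Fang and Klaus \cite{FK} for $n=4$ and to Fang and Wang \cite{FW} for $n=5,6,7$. Baraglia \cite{Ba} showed that the Sullivan data determine the $\alpha$-invariant.

\medskip
The closest work is that of Crowley and Nagy \cite{CN}, who proved the smooth statement for $n=4$. We take from them the description of a complete intersection by fibrewise power maps, as well as the use of the Segal conjecture for the circle. We recall that they have also announced further special cases, including one for primes not dividing $d$, and we claim no priority for these. To our knowledge, no proof has been published in any dimension $n\geq5$.

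\medskip
We prove the conjecture for $3\leq n\leq 11$ (Theorem \ref{thm-low}). For arbitrary $n$, we show that a counterexample would need a prime $p$ with
\[
(p-1)(p^2-p-1)\leq n\qquad\text{and}\qquad
2\log_p(n+1)<\nu_p(d)<\big\lfloor \tfrac{n+1}{p-1}\big\rfloor
\]
(Theorem \ref{thm-main} and Corollary \ref{cor-all}). The total degrees left open thus have density less than $n^{-5/3}$. For comparison, those covered by the Kreck-Traving condition have density at most $2^{-n-2}$.

\medskip
A multidegree determines a twist $\Xi$ over $\CP^n$ and a section $\eta$ of the associated bundle of spectra, as in the schematic picture
\[
\xymatrix@C=4em{
\ud \ar@{|->}[r] & (\Xi,\eta)\ar@{|->}[r]\ar@{|->}[d]_{(\Ph,\ \deg)} & \text{cobordism class of }X_n(\ud)\\
& (\text{Pontrjagin classes},\ d)\ar@{-->}[ur]
}
\]
We construct the dashed arrow one prime at a time. Integrality shows that the Sullivan data determine the individual valuations $\nu_p(d_i)$ unless $\nu_p(d)$ is fairly large. If these valuations agree, the two sections differ by an invertible section, which is a finite difference of high order and so is harmless on $\CP^n$. If they do not agree, we improve the filtration estimate of Kreck and Traving. For $n\leq 11$ the two cases leave no gap.

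\medskip
The paper is organized as follows. In Sec.~\ref{Sec-tw} we describe the twists, define the obstruction, prove the integrality statement, and study invertible sections. In Sec.~\ref{Sec-ss} we show that the obstruction vanishes, using the AHSS in Sec.~\ref{Sec-AHSS} and the Adams spectral sequence in Sec.~\ref{Sec-Adams}. The applications are in Sec.~\ref{Sec-apps}.

\section{Twisting cobordism over projective space}\label{Sec-tw}

\subsection{The twists of a complete intersection}

Throughout, $n\geq3$, $m=\lfloor n/2\rfloor$ and $Y=\CP^n$. Let $L$ be the hyperplane bundle and $x=c_1(L)$. We write $\psi^a$ for a cellular self-map of $\CP^\infty$ classifying $L^a$, and also for pullback along it. Let $r$ denote realification and put $y=r(L)-2$. By \cite{Fu},
\[
\KO(\CP^\infty)=\Z[[y]],\qquad \KO(\CP^{2m})=\Z[y]/(y^{m+1}).
\]
Complexification is injective on these rings and sends $y$ to $L+L^{-1}-2=(L-1)^2/L$. In particular $\Ph(y)=x^2+\cdots$.

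An oriented virtual bundle $\xi$ of rank zero defines a bundle of sphere spectra $S^\xi$. For a ring spectrum $E$, let $E^0(Y;\xi)$ be the group of homotopy classes of sections of $E\wedge S^\xi$. Sections can be multiplied, in which case their twists add. Restriction to a point defines the \emph{degree}, with values in $\pi_0E$. The top cell of $\CP^j$ gives a map $c^*:\pi_{2j}E\to E^0(\CP^j;\xi)$, and
\begin{equation}\label{topcell}
s\cdot c^*b=c^*(\deg(s)\,b),\qquad \psi^a c^*b=c^*(a^jb).
\end{equation}

Let $BO\langle l\rangle$ be the $(l-1)$-connected cover of $BO$, and set
\[
M=MO\langle 4m+1\rangle,\qquad \ft=\tau_{\leq 4m}\,bso .
\]
Bundles lifted to $BO\langle4m+1\rangle$ are $M$-oriented, so the map $bso\to bsl_1M$ factors through $\ft$ (see \cite{ABGHR}). Thus $\ft$ is a spectrum of twists for $M$.

\begin{lemma}[Twists have no automorphisms]\label{lem-aut}
We have $bso^{-1}(Y)=\ft^{-1}(Y)=0$, and likewise after $p$-completion.
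\end{lemma}

\begin{proof}
The terms of the AHSS in total degree $-1$ are $H^{8i}(Y;\pi_{8i+1})$ with $i\geq1$ and $\pi_{8i+1}=\Z/2$. Each receives a differential $d_2$ from $H^{8i-2}(Y;\pi_{8i})$, given by reduction mod 2 followed by $Sq^2$ \cite{Fu}\cite{GS}. This is onto, since $Sq^2x^{4i-1}=x^{4i}$. All groups involved are finitely generated, so the completed statement follows.
\end{proof}

Hence an isomorphism between two twists on $Y$ is unique up to homotopy, integrally or $p$-adically, and we use it to identify their twisted groups.

\medskip
From now on, $\ud$ and $\ud'$ are multidegrees with the same Sullivan data in dimension $n$. After inserting entries equal to $1$, both have length $k$. Put
\[
\Xi=\sum_i r(L^{d_i}-L),\qquad \Xi'=\sum_i r(L^{d_i'}-L),\qquad \Theta=\Xi'-\Xi .
\]
The stable normal bundle of $X_n(\ud)$ is the pullback of $\Xi-(n+1)L$. Equality of the Pontrjagin classes therefore says that
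\begin{equation}\label{sums}
\sum_i d_i^{2j}=\sum_i (d_i')^{2j}\qquad\text{for } 0\leq j\leq m .
\end{equation}

\begin{lemma}[Comparison of the twists]\label{lem-theta}
We have $\Theta\in y^{m+1}\Z[y]$. On $Y$, the class $2\Theta$ vanishes, and $\Xi$ and $\Xi'$ have the same image in $\ft^0(Y)$.
\end{lemma}

\begin{proof}
The class $\Theta$ is an integer polynomial in $y$, and $\Ph(\Theta)$ is divisible by $x^{2m+2}$ by \eqref{sums}. This gives the first claim, so $\Theta$ is trivial on $\CP^{2m}$. Hence $\Theta|_Y$ is pulled back from $Y/\CP^{2m}$, which is a point or $S^{4m+2}$. Finally, $\pi_{4m+2}BO$ is killed by $2$ and $\pi_{4m+2}\ft=0$.
\end{proof}

\subsection{The obstruction class}

For $a\geq1$, the fibrewise power map $L\to L^a$ is proper. It defines a section $\eta(a)$ of $S^{L^a-L}$ over $\CP^\infty$, of degree $a$. Composing power maps gives
\begin{equation}\label{cocycle}
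\eta(ab)=\eta(a)\cdot\psi^a\eta(b).
\end{equation}
Put $\eta=\prod_i\eta(d_i)$ and $\eta'=\prod_i\eta(d_i')$. These are sections of $S^\Xi$ and $S^{\Xi'}$, both of degree $d$.

\begin{definition}[The obstruction]
Using Lemmas \ref{lem-aut} and \ref{lem-theta}, we define
\[
\delta=\eta'-\eta\in M^0(Y;\Xi).
\]
Its image in the $p$-completion is denoted $\delta_p$.
\end{definition}

We use the following theorem of Kreck \cite[Prop.~10]{Kr} (see also \cite[Sec.~2]{CN}). Equip $B=\CP^\infty\times BO\langle n+1\rangle$ with the sum of $\Xi-(n+1)L$ and the universal bundle. \emph{Suppose that two complete intersections of dimension $n\geq3$ have the same Euler characteristic, and carry $B$-bordant normal $B$-structures whose maps to $B$ are $n$-connected. Then they are diffeomorphic.}

\begin{proposition}[Reduction to the obstruction]\label{prop-red}
If $\delta_p=0$ for all primes $p$, then $X_n(\ud)$ and $X_n(\ud')$ are diffeomorphic.
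\end{proposition}

\begin{proof}
The group $M^0(Y;\Xi)$ is finitely generated, so $\delta=0$. Atiyah duality identifies this group with the bordism group of $2n$-manifolds over $Y\times BO\langle4m+1\rangle$, with normal bundle the sum of $\Xi-(n+1)L$ and the universal bundle.

We identify the class of $\eta$, as in \cite{CN}. The total space of $L^{\oplus k}\to Y$ is $\CP^{n+k}\setminus\CP^{k-1}$. Choose generic holomorphic sections $q_i$ of $L^{d_i}$ over $Y$. The map $(z_i)\mapsto(z_i^{d_i})$ is transverse to the section $(q_i)$, and the preimage $\{z_i^{d_i}=q_i\}$ is a smooth complete intersection of multidegree $\ud$. So $\eta$ is represented by $X_n(\ud)\to Y$.

Likewise $\eta'$ is represented by $X_n(\ud')\to Y$, with the lift of $\Theta$ as its map to $BO\langle4m+1\rangle$. Since $4m+1\geq n+1$, we obtain $B$-bordant $B$-structures. Both maps to $B$ are $n$-connected by the Lefschetz hyperplane theorem, so Kreck's theorem applies.
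\end{proof}

\subsection{Integrality via the Pontrjagin character}

Fix a prime $p$ and write $\nu=\nu_p(d)$. For $a\geq1$, let $k_a$ and $k_a'$ be the numbers of entries of $\ud$ and $\ud'$ divisible by $p^a$. Both sequences are nonincreasing, with sum $\nu$. We say that \emph{the valuations agree at $p$} if $k_a=k_a'$ for all $a$. Put
\[
\varphi_a=p^{a-1}(p-1),\qquad T_p(n)=\min_{e\geq1}\ e\big(\lfloor n/\varphi_e\rfloor+2\big).
\]

\begin{proposition}[The Sullivan data detect the valuations]\label{prop-val}
If $e$ is the least index with $k_e\neq k_e'$, then
\[
\nu\geq e\big(\lfloor n/\varphi_e\rfloor+2\big).
\]
In particular, the valuations agree at $p$ whenever $\nu<T_p(n)$.
\end{proposition}

\begin{proof}
Put $t=L-1$, so that $1+t=\exp(x)$ rationally. Let $[a]=((1+t)^a-1)/t$, the image of $\eta(a)$ in K-theory. There are rational numbers $b_j$ with
\[
\exp(ax)-1=ax\,\exp(ax/2)\exp\Big(\sum_{j\geq1}b_j(ax)^{2j}\Big).
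\]
By \eqref{sums} and the equality of total degrees, it follows that
\begin{equation}\label{Kcong}
\prod_i[d_i]\equiv(1+t)^{h}\prod_i[d_i']\pmod{t^{n+1}},\qquad h=\tfrac12\sum_i(d_i-d_i').
\end{equation}
Here $h$ is an integer, by \eqref{sums} with $j=1$.

Let $G_a=\Phi_{p^a}(1+t)/p$, where $\Phi_{p^a}$ is the cyclotomic polynomial. It has degree $\varphi_a$, constant term $1$ and leading coefficient $1/p$. Its other coefficients are integers. In $\Z_p[[t]]$, the series $[d_i]$ is a unit times $\prod_{1\leq a\leq\nu_p(d_i)}pG_a$. Set $\kappa_a=k_a-k_a'$. Since $\sum_a\kappa_a=0$, equation \eqref{Kcong} shows that $\prod_{a\geq e}G_a^{\kappa_a}$ is congruent modulo $t^{n+1}$ to an element of $\Z_p[[t]]$. By symmetry we may assume that $\kappa:=\kappa_e>0$.

Let $\mathcal R\subset\mathbb Q_p[[t]]$ consist of the series whose coefficient of $t^i$ has valuation at least $-i/\varphi_{e+1}$, for all $i$. This is a ring. It contains $\Z_p[[t]]$, and it contains $G_a^{\pm1}$ for $a>e$. Hence $G_e^\kappa$ is congruent modulo $t^{n+1}$ to an element of $\mathcal R$. But the coefficient of $t^{\kappa\varphi_e}$ in $G_e^\kappa$ has valuation $-\kappa$, which is smaller than $-\kappa\varphi_e/\varphi_{e+1}=-\kappa/p$. Therefore $\kappa\varphi_e>n$.

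Finally, some $a>e$ has $\kappa_a<0$, so that $k_e'\geq k_a'\geq1$. Thus $k_e\geq\kappa+1\geq\lfloor n/\varphi_e\rfloor+2$, and $\nu\geq e\,k_e$.
\end{proof}

\subsection{Invertible sections}

From here until Theorem \ref{thm-main}, all spectra and bundles are $p$-completed. Let $\fg$ be the fibre of $J:bso\to bsl_1\Sph$, so that $\Omega^\infty\fg$ is the completion of $G/O$. A class in $\fg^0$ is an isomorphism class of pairs $(\xi,s)$, where $s$ is a section of $S^\xi$ of degree one. Addition is the product of pairs. For $u\geq1$ prime to $p$ we have the class
\[
\gamma(u)=\big(r(L^u-L),\ \eta(u)/u\big)\in\fg^0(\CP^\infty).
\]
Let $g=3$ if $p=2$, and let $g$ be a primitive root modulo $p^2$ otherwise. Then the integers $\pm g^a$ are dense in $\Z_p^\times$.

\begin{lemma}[Rigidity over $\CP^\infty$]\label{lem-segal}
A class in $\fg^0(\CP^\infty)$ is determined by its bundle.
\end{lemma}

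\begin{proof}
A class with trivial bundle comes from a map $\CP^\infty\to SL_1\Sph$. Such maps are classified by the reduced stable cohomotopy of $\CP^\infty$ in degree zero. This vanishes by the Segal conjecture for the circle \cite{Fe}\cite{Ra1}.
\end{proof}

The next lemma is a standard cross-effect argument; compare Snaith's description of K-theory in terms of $\CP^\infty$ \cite{Sn}.

\begin{lemma}[Finite differences]\label{lem-diff}
Let $E$ be a spectrum and $\alpha\in E^0(\CP^\infty)$. Define an additive map $\Lambda:\Z[L^{\pm1}]\to E^0(\CP^\infty)$ by $\Lambda(L^a)=\psi^a\alpha$.

\noindent{\bf (i)} If $\theta$ is divisible by $(L-1)^{j+1}$, then $\Lambda(\theta)$ vanishes on $\CP^j$.

\noindent{\bf (ii)} On $\CP^j$ we have $\Lambda((L-1)^j)=c^*\varepsilon$ for some $\varepsilon\in\pi_{2j}E$. If $j$ is odd and $\psi^{-1}\alpha=\alpha$, we may take $2\varepsilon=0$.
\end{lemma}

\begin{proof}
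Write $A=\Sigma^\infty_+\CP^\infty=\Sph\vee\bar A$, and let $P=\mathrm{id}-\psi^0$ be the projector onto $\bar A$. Let $\Delta$ be the iterated diagonal and $\mu$ the multiplication induced by the tensor product. Then
\[
\Lambda\big(L^a(L-1)^i\big)=\alpha\circ\mu\circ(\psi^a\wedge P^{\wedge i})\circ\Delta .
\]
This factors through $A\wedge\bar A^{\wedge i}$, which is $(2i-1)$-connected. Taking $i=j+1$ proves (i).

For (ii), the map $\Sigma^\infty_+\CP^j\to\bar A^{\wedge j}$ pulls $x\otimes\cdots\otimes x$ back to $x^j$. It is therefore the collapse to $S^{2j}$ followed by the inclusion of the bottom cell. Let $\varepsilon$ be the restriction of $\alpha\circ\mu$ to that cell. The map $\psi^{-1}$ commutes with $P$ and $\mu$, and acts on the cell with degree $(-1)^j$. So $\varepsilon=-\varepsilon$ under the stated hypotheses.
\end{proof}

\begin{proposition}[Invertible sections of high filtration]\label{prop-lambda}
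\mbox{}

\noindent{\bf (i)} For $\vartheta\in y\Z_p[[y]]$ there is a unique class $\lambda(\vartheta)\in\fg^0(\CP^\infty)$ with bundle $(\psi^g-1)\vartheta$.

\noindent{\bf (ii)} Suppose that $\vartheta=y^{m+1}f(y)$. If $n$ is even or $p$ is odd, then $\lambda(\vartheta)|_Y=0$. Otherwise $\lambda(\vartheta)|_Y=f(0)\,c^*\varepsilon$, where $\varepsilon\in\pi_{2n}\fg$ and $2\varepsilon=0$.
\end{proposition}

\begin{proof}
Apply Lemma \ref{lem-diff} to $\alpha=\gamma(g)$. We have $\psi^{-1}\alpha=\alpha$ by Lemma \ref{lem-segal}, since $r(L^{-a})=r(L^a)$. The group $\fg^0(\CP^\infty)$ is the limit of the finitely generated $\Z_p$-modules $\fg^0(\CP^j)$. So Lemma \ref{lem-diff}(i) extends $\Lambda$ to a continuous $\Z_p$-linear map on $\Z_p[[L-1]]$. The bundle of $\Lambda(\theta)$ is $(\psi^g-1)r(\theta)$, as this holds for $\theta=L^a$.

Write $\vartheta=yh(y)$ and put $\theta=(L-1)h(y)$. Then $\theta+\bar\theta=yh(y)$, so $r(\theta)=\vartheta$. Thus $\lambda(\vartheta)=\Lambda(\theta)$ has the required bundle, and it is unique by Lemma \ref{lem-segal}. In the situation of (ii),
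\[
\theta\equiv f(0)(L-1)^{2m+1}\pmod{(L-1)^{2m+2}},
\]
and the claim follows from the two parts of Lemma \ref{lem-diff}.
\end{proof}

\section{The spectral sequences for the twisted theory}\label{Sec-ss}

\subsection{The obstruction in the AHSS}\label{Sec-AHSS}

In this subsection we work with sections of $S^\Xi$ itself. By Lemma \ref{lem-aut}, any $p$-adic isomorphism $\Xi\cong\Xi'$ over $Y$ induces the identification used to define $\delta_p$. It is therefore enough to find one which carries $\eta$ to $\eta'$.

\begin{proposition}[Equal valuations]\label{prop-equal}
If the valuations agree at $p$, then $\delta_p=0$.
\end{proposition}

\begin{proof}
Order the degrees so that $d_i=p^{e_i}u_i$ and $d_i'=p^{e_i}u_i'$, with $u_i$ and $u_i'$ prime to $p$. Since $\prod u_i=\prod u_i'$, equation \eqref{cocycle} gives
\[
(\Xi',\eta')\cong(\Xi,\eta)\cdot U,\qquad U=\sum_i\psi^{p^{e_i}}\big(\gamma(u_i')-\gamma(u_i)\big)\in\fg^0(\CP^\infty).
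\]
The bundle of $U$ is $\Theta$.

The image of $\psi^g-1$ on $y\Z_p[[y]]$ is compact, hence closed. It contains $r(L^{\pm g^ab}-L^b)$ for all $a,b\geq0$. By density it contains $r(L^{ub}-L^b)$ for all $u$ prime to $p$. Hence $\Theta=(\psi^g-1)\vartheta$ for some $\vartheta$, and $U=\lambda(\vartheta)$.

The operator $\psi^g-1$ is triangular with respect to the powers $y^j$, with nonzero diagonal entries $g^{2j}-1$. So Lemma \ref{lem-theta} gives $\vartheta=y^{m+1}f(y)$. If $n$ is even or $p$ is odd, then $U|_Y=0$ by Proposition \ref{prop-lambda}, and we are done. It remains to treat $p=2$ and $n=2m+1$, where $U|_Y=f(0)c^*\varepsilon$ with $2\varepsilon=0$.

\smallskip
\emph{The case of even $d$.} We have $\pi_{2n}SO=0$, and $J$ is injective on $\pi_{2n-1}SO$ \cite{Ad}. So $\pi_{2n}\Sph\to\pi_{2n}\fg$ is an isomorphism. Thus $U|_Y=(0,1+c^*b)$ with $2b=0$. By \eqref{topcell}, $\eta'=\eta+c^*(db)=\eta$.

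\smallskip
\emph{The case of odd $d$.} We show that $f(0)$ is even. Put $Q(z)=\prod_{j=0}^m(z^2-(2j+1)^2)$. Comparing coefficients of $x^{2m+2}$ in $\Ph(\Theta)$ and using \eqref{sums}, we get
\[
(9^{m+1}-1)f(0)=\frac{2}{(2m+2)!}\sum_i\big(Q(d_i')-Q(d_i)\big).
\]
All the degrees are odd, and $Q(2s+1)=4^{m+1}(2m+2)!\binom{s+m+1}{2m+2}$. Hence the right side is divisible by $2^{2m+3}$. Since $\nu_2(9^{m+1}-1)=3+\nu_2(m+1)$, we obtain $\nu_2(f(0))\geq2m-\nu_2(m+1)\geq1$. So $U|_Y=0$.
\end{proof}

The same invertible sections restrict where the leading term of the obstruction can lie in the AHSS.

\begin{proposition}[Large primes]\label{prop-large}
If $p$ is odd and $n<(p-1)(p^2-p-1)$, then $\delta_p=0$.
\end{proposition}

\begin{proof}
By Lemma \ref{lem-theta} we have $\Xi\cong\Xi'$ on $Y$, $p$-adically. So we may form $\sigma=\eta'-\eta\in\Sph^0(Y;\Xi)$, which maps to $\delta_p$.

By \eqref{cocycle}, $\eta(g)\cdot\psi^g\eta(d_i)=\eta(d_i)\cdot\psi^{d_i}\eta(g)$. It follows that
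\[
\psi^g(\Xi,\eta)\cong(\Xi,\eta)\cdot\lambda(\Xi),
\]
and similarly for $\ud'$. By Proposition \ref{prop-lambda}, $\lambda(\Xi')-\lambda(\Xi)=\lambda(\Theta)$ vanishes on $Y$. Write $(\zeta,s)$ for the common restriction of $\lambda(\Xi)$ and $\lambda(\Xi')$. Isomorphisms of twists being unique, we get $\psi^g\sigma=\sigma\cdot s$.

Suppose that $\sigma\neq0$, and let $j$ be least with $\sigma|_{\CP^j}\neq0$. Then $j\geq1$, since $\sigma$ has degree zero, and $\sigma|_{\CP^j}=c^*b$ with $0\neq b\in\pi_{2j}\Sph$. Since $s$ is invertible of degree one, \eqref{topcell} gives $(g^j-1)c^*b=0$. Hence $p-1$ divides $j$.

Put $q=2(p-1)$. In the Adams-Novikov spectral sequence for the sphere, $E_2^{i,t}=0$ unless $q$ divides $t$. Moreover $E_2^{0,t}=0$ for $t>0$, and $E_2^{2a,t}=0$ for $t<apq$ \cite[Chs.~4, 5]{Ra2}. The stem $2j$ is a positive multiple of $q$, so $b$ is detected in a filtration $2a$ which is a positive multiple of $q$. Therefore $2j\geq a(pq-2)\geq(p-1)(pq-2)$. This contradicts $j\leq n$.
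\end{proof}

\subsection{The obstruction in the Adams spectral sequence}\label{Sec-Adams}

We now consider the mod $p$ Adams filtration on the spectra of sections. Write $\Ext^{s,t}(E)$ for the $E_2$-term of a spectrum $E$, and $h_0\in\Ext^{1,1}(\Sph)$ for the class detecting $p$.

We first record the low-degree structure of $M$. The reduced mod $p$ cohomology of $BO\langle4m+1\rangle$ vanishes in degrees $\leq2n$ unless $p=2$ and $n\equiv1\pmod4$. In that case it is spanned in this range by the fundamental class $\iota$, of degree $2n-1$, and by $Sq^1\iota$ \cite{St}. This has two consequences.

\begin{enumerate}
\item[{\bf (a)}] Every map $Y\to BO\langle4m+1\rangle$ is zero on reduced mod $p$ cohomology, since $Y$ has no odd cohomology.
\item[{\bf (b)}] The $2n$-skeleton of $M/\Sph$ is trivial or is $\Sigma^{2n-1}\Sph/2$. So for $1\leq j\leq n$ the map $\Ext^{s,s+2j}(\Sph)\to\Ext^{s,s+2j}(M)$ is onto, except possibly when $p=2$ and $s=1$.
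\end{enumerate}

\begin{lemma}[Vanishing in high filtration]\label{lem-van}
Let $s_0\geq1$, with $s_0\geq2$ if $p=2$. Suppose that $\Ext^{s,s+2j}(\Sph)=0$ for all $s\geq s_0$ and $1\leq j\leq n$. Then every class in $M^0(Y;\Xi)$ of degree zero and Adams filtration at least $s_0$ is zero. The hypothesis on $\Ext$ holds if $s_0>(n+1)/(p-1)$.
\end{lemma}

\begin{proof}
Let $F$ be the spectrum of sections of $M\wedge S^\Xi$. The cells of $Y$ filter $F$ with layers $\Sigma^{-2j}M$ for $0\leq j\leq n$, giving short exact sequences in homology. By (b), restriction to a point $\Ext^{s,s}(F)\to\Ext^{s,s}(M)=\F_p\{h_0^s\}$ is injective for $s\geq s_0$. A nonzero class of filtration $s\geq s_0$ therefore has degree detected by a nonzero multiple of $h_0^s$, so its degree is nonzero.

The last assertion follows from the vanishing theorem \cite[Thm.~3.4.5]{Ra2}. It states that $\Ext^{s,t}(\Sph)=0$ for $0<t-s<2s-3$ if $p=2$, and for $0<t-s<2(p-1)s-2$ if $p$ is odd.
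\end{proof}

The first claim below is the estimate of Kreck and Traving. The second gains one more filtration.

\begin{lemma}[Filtration of the obstruction]\label{lem-filt}
The class $\delta_p$ has Adams filtration at least $\nu$. If $k_1=k_1'$, it has filtration at least $\nu+1$.
\end{lemma}

\begin{proof}
Put $z_a=\psi^{p^{a-1}}\eta(p)$. By \eqref{cocycle},
\[
\eta=v\cdot\prod_{a\geq1} z_a^{k_a},
\]
where $v$ is a section of degree $u=d/p^\nu$. Each $z_a$ has degree $p$, so it is zero in mod $p$ homology and has filtration at least one. Filtrations add under products. The same applies to $\eta'$, which proves the first claim.

The homology of the spectrum of sections of $S^\xi$ is $H^{-*}(Y;\F_p)\cdot\omega_\xi$, where $\omega_\xi$ is the Thom class. The map $\psi^p$ is zero on reduced mod $p$ cohomology. Hence the comodule map that it induces on these homology groups factors through restriction to a point. For $a\geq2$, the section $z_a=\psi^pz_{a-1}$ is thus represented in $\Ext^{1,1}$ by $h_0$ times the Thom class. The section $v$ is represented in $\Ext^{0,0}$ by $u$ times the Thom class.

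Now assume that $k_1=k_1'$, and write $\eta=z_1^{k_1}\eta_0$ and $\eta'=z_1^{k_1}\eta_0'$. Each of $\eta_0$ and $\eta_0'$ is represented by $uh_0^{\nu-k_1}$ times the Thom class of its twist. These twists differ by $\Theta$. In $M$-theory they are identified by the lift of $\Theta$ to $BO\langle4m+1\rangle$, and by (a) this identification carries one Thom class to the other in homology. So $\eta_0'-\eta_0$ has filtration at least $\nu-k_1+1$. Multiplying by $z_1^{k_1}$ gives the second claim.
\end{proof}

\begin{proposition}[Large valuations]\label{prop-high}
We have $\delta_p=0$ if $k_1\neq k_1'$, or if $\nu\geq\lfloor(n+1)/(p-1)\rfloor$.
\end{proposition}

\begin{proof}
If $k_1\neq k_1'$, Proposition \ref{prop-val} gives $\nu\geq\lfloor n/(p-1)\rfloor+2>(n+1)/(p-1)$. If $k_1=k_1'$, the hypothesis gives $\nu+1>(n+1)/(p-1)$. In both cases Lemmas \ref{lem-van} and \ref{lem-filt} apply.
\end{proof}

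Propositions \ref{prop-red}, \ref{prop-val}, \ref{prop-equal}, \ref{prop-large} and \ref{prop-high} now combine to give the main result.

\begin{theorem}[The Sullivan conjecture outside a window of valuations]\label{thm-main}
Let $n\geq3$, and let $X_n(\ud)$ and $X_n(\ud')$ have the same Sullivan data. Suppose that each prime $p$ with $(p-1)(p^2-p-1)\leq n$ satisfies one of the following conditions:

\noindent{\bf (i)} the valuations agree at $p$;

\noindent{\bf (ii)} $\nu_p(d)<T_p(n)$;

\noindent{\bf (iii)} $\nu_p(d)\geq\lfloor(n+1)/(p-1)\rfloor$.

\noindent Then $X_n(\ud)$ and $X_n(\ud')$ are diffeomorphic.
\end{theorem}

\subsection{Applications}\label{Sec-apps}

We need two elementary estimates:
\begin{equation}\label{Tbounds}
\begin{aligned}
T_2(n)&\geq10 &&\text{if } n\geq8,\\
T_p(n)&\geq6 &&\text{if $p$ is odd and } n\geq(p-1)(p^2-p-1).
\end{aligned}
\end{equation}
For the first, the terms $e=1,2,3,4$ of the minimum are at least $10,12,12,12$. For the second, the terms $e=1,2$ are at least $7,6$. In both cases each later term is at least $2e$.

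\subsubsection*{\bf (I) Low-dimensional complete intersections}

\begin{theorem}[The Sullivan conjecture up to dimension eleven]\label{thm-low}
For $3\leq n\leq11$, complete intersections of complex dimension $n$ with the same total degree, Pontrjagin classes and Euler characteristic are diffeomorphic.
\end{theorem}

\begin{proof}
We show that $\delta_p=0$ for every $p$. Proposition \ref{prop-large} covers all odd primes except $p=3$ when $n=10,11$. In those cases $T_3(n)\geq6\geq\lfloor(n+1)/2\rfloor$, so condition (ii) or (iii) of Theorem \ref{thm-main} holds.

For $p=2$ we have the following values.
\[
\begin{array}{c|ccccccccc}
n&3&4&5&6&7&8&9&10&11\\ \hline
T_2(n)&5&6&7&8&8&10&10&10&10
\end{array}
\]
For $n\leq9$ this gives $T_2(n)\geq n+1$, so again (ii) or (iii) holds.

Let $n=10$ or $11$. By Propositions \ref{prop-val}, \ref{prop-equal} and \ref{prop-high}, we may assume that $\nu\geq10$ and $k_1=k_1'$. Then $\delta_2$ has filtration at least $11$ by Lemma \ref{lem-filt}. By the vanishing theorem, the only groups $\Ext^{s,s+2j}(\Sph)$ with $s\geq11$ and $1\leq j\leq11$ which could be nonzero lie in stems $20$ and $22$. In the standard chart \cite[App.~A3]{Ra2}, the top classes in these stems are $h_0^2g$ in filtration $6$ and $h_0^2Pd_0$ in filtration $10$. So Lemma \ref{lem-van} applies with $s_0=11$.
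\end{proof}

\subsubsection*{\bf (II) Arbitrary dimensions}

\begin{corollary}[Conditions on the total degree]\label{cor-all}
Let $n\geq3$. The Sullivan conjecture holds for total degree $d$ in each of the following cases.

\noindent{\bf (i)} $d$ is divisible neither by $2^{10}$ nor by the sixth power of an odd prime.

\noindent{\bf (ii)} $p^{\nu_p(d)}\leq(n+1)^2$ for every prime $p$ with $(p-1)(p^2-p-1)\leq n$.

\noindent The integers $d$ which fail (ii) have density less than $n^{-5/3}$.
\end{corollary}

\begin{proof}
Case (i) follows from Theorem \ref{thm-low} for $n\leq11$, and from Theorem \ref{thm-main} and \eqref{Tbounds} for larger $n$.

For (ii), it suffices to show that $p^{T_p(n)}>(n+1)^2$. Given $e$, put $j=\lfloor n/\varphi_e\rfloor$, so that $n+1\leq(j+1)\varphi_e$. Then
\[
p^{e(j+2)}\geq p^j\big(\tfrac{p}{p-1}\big)^2\varphi_e^2>(j+1)^2\varphi_e^2\geq(n+1)^2 .
\]
The strict inequality follows from $2^{j+2}>(j+1)^2$ if $p=2$. For odd $p$ it follows from $p^j\geq(j+1)^2$, except when $(p,j)=(3,1)$, where it reads $27/4>4$.

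Finally, the primes in (ii) satisfy $(p-1)^3\leq n$, so there are at most $n^{1/3}$ of them. Each excludes a set of density less than $(n+1)^{-2}$.
\end{proof}

\subsubsection*{\bf (III) Diffeomorphic families}

The counting argument of Libgober and Wood \cite{LW} shows that these results are not vacuous, even for the simplest total degrees.

\begin{corollary}[Families of square-free degree]
For all $n\geq3$ and $N\geq1$, there are $N$ distinct multidegrees, with the same odd square-free total degree, whose complete intersections of dimension $n$ are diffeomorphic.
\end{corollary}

\begin{proof}
Group the first $2K$ odd primes into $K$ pairs and multiply within each pair. This produces at least $K!$ distinct multidegrees with the same total degree. The number of possible values of the power sums $(\sum d_i,\dots,\sum d_i^n)$ is bounded by a polynomial in $K$. For large $K$, therefore, some $N$ of the multidegrees have equal power sums. They then have equal Chern classes and equal Sullivan data, and Corollary \ref{cor-all}(i) applies.
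\end{proof}

\begin{remark}[What remains open]
Our argument does not decide the conjecture when the valuations disagree at some prime $p$ with $(p-1)(p^2-p-1)\leq n$ and $T_p(n)\leq\nu_p(d)<\lfloor(n+1)/(p-1)\rfloor$. After Theorem \ref{thm-low}, the first such cases have $n=12$ and $2^{10}\mid d$.
\end{remark}

\end{document}
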